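\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CFK}{\mathbf{CFK}}
\newcommand{\bg}{\boldsymbol\gamma^-}
\newcommand{\ba}{\boldsymbol\alpha}
\newcommand{\bb}{\boldsymbol\beta}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\handle}{handle}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Res}{Res}

\title{The handle mnemonic for the full knot Floer complex}
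\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kotelskiy, Watson and Zibrowius obtain the immersed curve of the exterior of a knot in $S^3$ from its knot Floer complex modulo $uv$ by attaching a handle. We prove a version with no relation on $u$ and $v$, for every knot in every closed oriented three-manifold. The full complex and its flip map are converted into a twisted complex of curves in the marked torus, over $\F_2[[U]]$. This object depends only on the exterior, and cutting it along any slope returns the full complex and flip map of the core of that Dehn filling. Pairing two such objects computes $\HF^-$ of the glued manifold. This proves two conjectures of Hanselman, in the setting of twisted complexes and without gradings.
\end{abstract}

\maketitle

Let $\F$ be the two-element field. For a knot $K$ in $S^3$ with exterior $M$, Lipshitz, Ozsv\'ath and Thurston compute the bordered invariant of $M$ from the knot Floer complex of $K$~\cite{LOT}. Kotelskiy, Watson and Zibrowius gave this result a geometric form~\cite[Theorem~2]{KWZ}. Over $\F[u,v]/(uv)$ the complex is a curve in a twice-punctured disk, attaching a handle turns it into the curve $\widehat{\HF}(M)$ of~\cite{HRW}, and cutting along the meridian reverses the process. The relation $uv=0$ discards the diagonal arrows of the complex, which enter into $\HF^-$. Our aim is to keep them, and to allow any ambient manifold.

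Both sides of the correspondence have to be enlarged. On the algebraic side we use \emph{flip complexes}. These are complexes over the $uv$-adic completion of $\F[u,v]$, together with an identification of their localizations at $u$ and at $v$. If $M$ has torus boundary and $(\mu,\lambda)$ is a framing of $\partial M$, the core of the filling $M(\mu)$ has a flip complex $\CFK(M,\mu,\lambda)$, made of its knot Floer complex and flip map~\cite{OS-surgery,Z2}. For a knot in $S^3$ the bigraded complex determines the flip map.

On the geometric side we use a torus $T$ with a marked point. A \emph{line} is an essential simple closed curve with a rank one local system. A \emph{curve} is a twisted complex of lines, that is, a finite union of lines with a bounding chain supported at their crossings. Polygons may cover the marked point, at the cost of a factor $U=uv$. Intersecting a curve with the meridian gives a flip complex, and we call this operation $\cut_{\mu,\lambda}$. All complexes are ungraded and completed at $U$. Precise definitions are in Sections~\ref{sec:alg}--\ref{sec:cut}.

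\begin{theorem}\label{thm:class}
For each framing, $\cut_{\mu,\lambda}$ is a bijection from equivalence classes of curves to homotopy classes of flip complexes. It induces quasi-isomorphisms $\CF(X,X')\to\Mor(\cut X,\cut X')$.
\end{theorem}

This is an ungraded form of the mirror symmetry of Lekili and Perutz~\cite{LP2}; we prove it directly because we need this particular functor. We write $\handle_{\mu,\lambda}$ for the inverse bijection. The main result is the following.

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected oriented three-manifold with $\partial M=-T$. There is a curve $\bg(M)$ in $T$, unique up to equivalence, such that for \emph{every} framing $(\mu,\lambda)$,
\[
\handle_{\mu,\lambda}\big(\CFK(M,\mu,\lambda)\big)\simeq\bg(M)
\qquad\text{and}\qquad
\cut_{\mu,\lambda}\big(\bg(M)\big)\simeq\CFK(M,\mu,\lambda).
\]
\end{theorem}

There is no homological hypothesis: $b_1(M)$ is arbitrary and $\mu$ may be the rational longitude. Thus the curve built from one knot displays the full complex and the flip map of the dual knot in all of its surgeries. The proof also describes $\bg(M)$ with no meridian chosen. It represents the module $L\mapsto\CF^-(M(L))$ defined by a Heegaard diagram of $M$, which plays the part of the bordered invariant.

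\begin{theorem}\label{thm:pair}
If $\partial M_1=\partial M_2=-T$, there is an isomorphism of $\F[[U]]$-modules
\[
\HF^-(-M_1\cup_T M_2)\cong\HF\big(\bg(M_1),\bg(M_2)\big).
\]
\end{theorem}

\begin{remark}
Hanselman~\cite{Han} represents the full complex and flip map of a null-homologous knot by an immersed curve with a bounding chain. He shows that it computes $\HF^-$ of surgeries, and the complex, though not the flip map, of the dual knot in an integer surgery. He conjectures that the curve depends only on the exterior and satisfies a general pairing theorem~\cite[Conjectures~1.6 and~1.7]{Han}. Theorems~\ref{thm:main} and~\ref{thm:pair} are these statements, with twisted complexes as the model for decorated curves and without gradings. Our proofs rely on Zemke's surgery and connected sum formulas~\cite{Z1,Z2}. Section~\ref{sec:comments} says more about this work, and about what is not proved here.
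\end{remark}

Since no meridian is preferred, one can argue on the two sides of a gluing in unrelated framings. This gives bounds that do not depend on the gluing map.

\begin{corollary}\label{cor:unknot}
Let $K_1,K_2\subset S^3$ have unknotting numbers $n_1,n_2$, and let $Y$ be obtained by gluing their exteriors by any orientation-reversing map. Then $U^{n_1+n_2}$ annihilates the torsion submodule of $\HF^-(Y)$.
\end{corollary}

\section{Algebraic objects}\label{sec:alg}

A \emph{complex} is a module with a square-zero endomorphism. Let $S=\F[[U]]$. Let $A$ and $B$ be the $U$-adic completions of $\F[u,v]$, where $U=uv$, and of $\F[U,t^{\pm1}]$. Define $S$-algebra maps $\sigma,\tau\colon A\to B$ by
\[
\sigma(u)=Ut^{-1},\quad\sigma(v)=t,\qquad\tau(u)=t^{-1},\quad\tau(v)=Ut.
\]
The letter $\rho$ ranges over $\{\sigma,\tau\}$, and $\rho^*$ denotes extension of scalars. We use three elementary facts.

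\begin{itemize}
\item[(A1)] The rings $A$ and $B$ are regular of dimension two. Each $\rho$ is flat, being a localization followed by a completion. Finitely generated projective $A$-modules are free. Indeed, modulo $U$ such a module is glued from free modules over $\F[u]$ and $\F[v]$ by a constant matrix, so it has a basis, and bases lift.
\item[(A2)] A quasi-isomorphism of finitely generated free complexes over $A$ or $B$ is a homotopy equivalence. The module of cycles of its cone is its own syzygy, hence projective.
\item[(A3)] A chain map between $U$-adically complete complexes without $U$-torsion is a quasi-isomorphism if and only if it is one modulo $U$.
\end{itemize}

A \emph{flip complex} $E=(C_0,C_1,f_\sigma,f_\tau)$ consists of finitely generated free complexes $C_0$ over $A$ and $C_1$ over $B$, and homotopy equivalences $f_\rho\colon\rho^*C_0\to C_1$. We also write $f_\rho$ for the $\rho$-linear map $C_0\to C_1$. The flip map is $f_\tau^{-1}f_\sigma$. Flip complexes are type~D structures over Zemke's surgery algebra~\cite{Z1}, and they form a differential category with
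\begin{gather*}
\Mor(E,E')=\Hom_A(C_0,C_0')\oplus\Hom_B(C_1,C_1')\oplus\bigoplus_\rho\Hom_B(\rho^*C_0,C_1'),\\
d(g_0,g_1,h_\rho)=(dg_0,\ dg_1,\ dh_\rho+f'_\rho g_0+g_1f_\rho),\\
(g_0',g_1',h_\rho')\circ(g_0,g_1,h_\rho)=(g_0'g_0,\ g_1'g_1,\ h'_\rho g_0+g_1'h_\rho).
\end{gather*}
Closed morphisms have mapping cones. If $g_0$ is a quasi-isomorphism, the morphism is a homotopy equivalence. To see this, note that both complexes of the cone are contractible by (A2). The identity of the cone is therefore homotopic to a morphism $(0,0,h_\rho)$, whose square is zero.

For $\psi\in B^\times$ let $\cO(\psi)=(A,B,1,\psi)$. The map $(g_0,g_1,h_\rho)\mapsto(g_0,\psi h_\sigma+h_\tau)$ is a quasi-isomorphism
\begin{equation}\label{eq:Gamma}
\Mor(\cO(\psi),E)\longrightarrow\Gamma_\psi(E):=\Cone(\psi f_\sigma+f_\tau\colon C_0\to C_1).
\end{equation}
Computing with monomials gives, for $c,c'\in S^\times$,
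\begin{equation}\label{eq:dim}
\dim H_*\big(\Mor(\cO(ct^d),\cO(c't^{d'}))/U\big)=
\begin{cases}|d-d'|&d\ne d',\\2&d=d'.\end{cases}
\end{equation}

The next proposition adapts the usual resolution of a coherent sheaf by ample line bundles.

\begin{proposition}\label{prop:gen}
Every flip complex $E$ is homotopy equivalent to an iterated mapping cone of objects $\cO(ct^n)$, with $c\in S^\times$ and $n\in\Z$. If $H_*(C_0)\cong A$, one such object suffices.
\end{proposition}

\begin{proof}
Put $N=H_*(C_0)$ and $N_1=H_*(C_1)$. By flatness each $f_\rho$ induces $\rho^*N\cong N_1$. By~\eqref{eq:Gamma}, any $x\in N$ with $f_\tau x=\psi f_\sigma x$ is the image of the generator under a closed morphism $\cO(\psi)\to E$. Let
\[
D_n=t^{-n}f_\sigma+f_\tau\colon N\to N_1.
\]

\emph{Rank one.} Suppose that $x$ generates $N\cong A$. Then $f_\tau x=\psi f_\sigma x$ for a unit $\psi$, so $E\simeq\cO(\psi)$. Modulo $U$ we have $\psi=t^n$ for some $n$. Replacing $x$ by $(1+U^ka)x$ multiplies $\psi$ by $1+U^k(\sigma+\tau)(a)$ modulo $U^{k+1}$. Modulo $U$, the image of $\sigma+\tau$ consists of all Laurent polynomials without constant term. Doing this for $k=1,2,\dots$ brings $\psi$ to the form $ct^n$.

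\emph{The kernels of the $D_n$ generate $N$.} Let $\mathfrak m$ be a maximal ideal of $A$. It contains $U$, hence $u$ or $v$. The two cases are symmetric, so suppose $v\in\mathfrak m$. Then $\mathfrak m$ also contains a nonzero polynomial $p(u)$ with $p(0)=0$. Modulo $U$, the space $D_n(\mathfrak mN)$ contains $V_-+t^{-n}V_+$, where
\[
V_-=p(t^{-1})f_\tau(N),\qquad V_+=tf_\sigma(N).
\]
Here $f_\tau(N)$ is an $\F[t^{-1}]$-module, $f_\sigma(N)$ is an $\F[t]$-module, and each generates $N_1/U$ over $\F[t^{\pm1}]$. If $x_1,\dots,x_r$ generate $N$, then for large $k$ the sum $V_-+V_+$ contains
\[
\big(p(t^{-1})\F[t^{-1}]+t^k\F[t]\big)f_\tau(x_i)\qquad(i=1,\dots,r),
\]
so it has finite codimension. The spaces $t^{-n}V_+$ increase and exhaust $N_1/U$. Thus for large $n$ the map $D_n\colon\mathfrak mN\to N_1$ is onto modulo $U$, and so onto by completeness. It follows that $\ker D_n$ surjects onto $N/\mathfrak mN$. Since $\mathfrak m$ was arbitrary, the claim follows.

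\emph{Reduction to free $N$.} By the claim, some finite sum of objects $\cO(t^{-n})$ maps to $E$ surjectively on $N$. Passing to the cone replaces $N$ by a syzygy. After two such steps $N$ is free, by (A1).

\emph{Lowering the rank.} Suppose $N$ is free of rank $r\ge2$. It suffices to find a unimodular element of some $\ker D_n$, since the cone of the resulting morphism has free homology of rank $r-1$. For large $n$ the map $D_n$ is onto, so solutions of $D_nx=0$ modulo $U$ lift. We may therefore work modulo $U$.

An element of $N/U$ is a pair of vectors $a\in\F[u]^r$, $b\in\F[v]^r$ which agree at the origin. Apply Birkhoff factorization to the matrix of $f_\tau^{-1}f_\sigma$ in $GL_r(\F[t^{\pm1}])$. After separate changes of basis over $\F[u]$ and $\F[v]$, the conditions on an element of $\ker D_n$ become
\[
a_i(t^{-1})=t^{-d_i}b_i(t),\qquad a(0)=Qb(0),
\]
where $Q\in GL_r(\F)$ and $d_i-n$ is independent of $n$. Take $n$ so large that all $d_i\ge2$, and fix a vector $b(0)\ne0$. The constant and $t^{d_i}$ coefficients of each $b_i$ are then prescribed, and those in between are free. We can choose $b_1$ of the form $t^j(1+t)^k$, and $b_2$ with $b_2(1)=1$. The resulting element vanishes at no point of $\{uv=0\}$, so it is unimodular.
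\end{proof}

\begin{example}
For the right-hand trefoil with its Seifert framing, $N$ is the ideal $(u,v)\subset A$ and $f_\rho=\rho$. It is generated by
\[
x=\sum_{k\ge0}U^{k^2}(u^{2k+1}+v^{2k+1})\in\ker D_2,\qquad
y=v+u^2+Uv^4+U^2u^5+\cdots\in\ker D_3,
\]
with the single syzygy $(y,x)$. So the flip complex is the cone of a morphism $\cO(t^{-5})\to\cO(t^{-2})\oplus\cO(t^{-3})$. The corresponding curve will consist of three lines.
\end{example}

\section{Geometric objects}\label{sec:geo}

\subsection*{The torus}
Let $T=\R^2/\Z^2$, with coordinates $(x,y)$. Fix a small $\epsilon>0$. Let $\Delta\subset D$ be the disks of radii $2\epsilon$ and $1/10$ about the origin, and put $w=(-\epsilon,0)$ and $z=(\epsilon,0)$. Fix a primitive of the area form on $T\smallsetminus\Delta$ for which the circles $\{x=\frac12\}$ and $\{y=\frac12\}$ are exact.

The standard framing has $\mu$ vertical and $\lambda$ horizontal. Following~\cite{Z2}, we use two copies of the meridian:
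\[
\mu_0=\{x=g(y)\},\qquad\mu_1=\{x=\tfrac12\}.
\]
Here $g$ is odd and supported in $[-\epsilon,\epsilon]$. On $[0,\epsilon]$ it increases to $g(\epsilon/2)=1$ and then decreases to $0$. So $\mu_0$ passes between $w$ and $z$, and meets $\mu_1$ in four points with $|y|<\epsilon$. Call the highest $\theta_\sigma$ and the lowest $\theta_\tau$.

Any other framing is the image of the standard one under a product of Dehn twists in the two circles above. For each framing, fix such a product which is exact and is the identity on $D$, and use it to transport all these data. We argue in standard coordinates throughout.

Fix a countable family $\cL$ of exact essential simple closed curves in $T\smallsetminus D$, in general position with each other and with the data of each framing. Choose it to contain:
\begin{itemize}
\item for each framing, infinitely many small perturbations of $\{y=\frac12\}$, any two meeting twice, which we call \emph{horizontal};
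\item for each framing, infinitely many small perturbations of $\mu_1$, each meeting $\mu_1$ twice, which we call \emph{vertical};
\item for each $L\in\cL$, infinitely many small perturbations of $L$ meeting $L$ twice.
\end{itemize}
Give each member an orientation and a generic marker point. A \emph{line} is a member of $\cL$ with a holonomy $c\in S^\times$. Lines are called distinct if the underlying members of $\cL$ are.

Let $a_0,\dots,a_k$ be distinct, each a line or one of the two meridians of a fixed framing. The operation
\[
m_k\colon\CF(a_0,a_1)\otimes\dots\otimes\CF(a_{k-1},a_k)\to\CF(a_0,a_k)
\]
counts immersed polygons with convex corners whose sides lie on $a_0,\dots,a_k$ in clockwise order. A polygon has weight
\begin{equation}\label{eq:weight}
u^{n_w}\,v^{n_z}\,t^{j}\cdot(\text{holonomies}).
\end{equation}
Here $j$ is the jump in its multiplicity from the left to the right of the point $(\frac12,0)\in\mu_1$, and a holonomy is raised to the signed number of times the boundary passes the marker. The weights lie in the completion of $\F[u,v,t^{\pm1}]$. They lie in $A$ if $\mu_1$ is absent, in $B$ if $\mu_0$ is absent, and in $S$ if both are absent; we always use the smallest of these rings. When both meridians occur, $m_k^\rho$ denotes the operation over $B$ obtained by applying $\rho$ and fixing $t$. The $A_\infty$ relations hold, and convergence is checked below.

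A \emph{curve} $X$ is a finite list of distinct lines $L_i$, with elements $b_{ij}\in\CF(L_i,L_j)$ for $i<j$ whose sum $b$ satisfies $\sum_km_k(b,\dots,b)=0$. The operations extend to curves without common lines by inserting copies of $b$, and the cone of a cycle in $\CF(X,X')$ is a curve~\cite[Section~3]{Sei}.

\subsection*{Heegaard diagrams}
The manifold $M$ has a Heegaard diagram $(\Sigma,\ba,\bb)$ with $\Sigma=T\#\Sigma_0$, where $\ba$ is a complete set of attaching circles in $\Sigma_0$. We form the connected sum inside $D$, away from $\Delta$, $\mu_0$ and $\{y=0\}$, and keep $\bb$ away from $\Delta$.

To each line or meridian $a$ associate $\bar a=a\cup\ba_a$, where the $\ba_a$ are small Hamiltonian translates of $\ba$ whose corresponding circles meet twice. Write $\CF(a,\bb)$ for $\CF^-(\bar a,\bb)$, with the weights~\eqref{eq:weight}. For a line $L$ with trivial holonomy this is $\CF^-$ of the Dehn filling $M(L)$. For $\mu_0$ it is the knot Floer complex of the core of $M(\mu)$. An intersection point $p\in a\cap a'$ is used as an input by way of $p\times\Theta^+$, where $\Theta^+$ is the top generator of $(\ba_a,\ba_{a'})$.

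Extend the area form and its primitive from $T\smallsetminus D$ to $\Sigma\smallsetminus\Delta$ so that $\ba$ is exact. The circles of $\bb$ are homologically independent, so a symplectic isotopy makes them exact too. Put them in general position.

Every finite subdiagram is now weakly admissible for $w$, and also for $z$. Indeed, suppose the boundary of a periodic domain contains $\mu_0$ with multiplicity $k$. On $\Delta$ its multiplicity is $m\pm k\lfloor x-g(y)\rfloor$ for some $m$. The floor takes the values $-2,-1,0,1$, with $-1$ at $w$ and $0$ at $z$. So if $k\ne0$ and $n_w$ or $n_z$ vanishes, both signs occur. If $k=0$ and $n_w=n_z=0$, the domain has zero area by exactness. Hence only finitely many nonnegative domains with given corners contribute modulo $U^N$. The same argument applies to $\Sigma=T$.

We use the standard theory of holomorphic polygons~\cite{OS,MO}, and the following stabilization theorem~\cite{HHSZ}, which serves the same purpose in~\cite{Z2}.

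\begin{itemize}
\item[(St)] Let $\phi$ be a domain in $T$ with sides on $a_0,\dots,a_k$. Count the rigid holomorphic polygons with sides on $\bar a_0,\dots,\bar a_k$ whose domain restricts to $\phi$, and which on $\Sigma_0$ have inputs $\Theta^+$ and a given output $\Theta$. If the connected sum neck is long enough, the result is the count of $\phi$ in $T$ when $\Theta=\Theta^+$, and zero otherwise.
\end{itemize}

The neck length depends on $\phi$, so we pass to a limit.

\begin{lemma}\label{lem:counts}
One can assign counts in $\F$ to all domains with sides on $\bar a_0,\dots,\bar a_{k-1},\bb$ so that:
\begin{enumerate}
\item the resulting operations, together with those in $T$, satisfy the $A_\infty$ relations;
\item any finitely many of the counts are the holomorphic counts for one generic choice of almost complex structures.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate the members of $\cL$, the meridians of all framings, and the domains in $T$. Choose coherent generic almost complex structures $J_n$ for the first $n$ attaching sets and $\bb$, with a neck so long that (St) holds for those of the first $n$ domains that occur. There are countably many domains in $\Sigma$, and $\F$ is finite. So along a subsequence every count is eventually constant. Take these limiting values. The $A_\infty$ relation for a fixed total domain in $T$, with fixed corners, involves finitely many nonnegative domains. It holds for $J_n$ once $n$ is large, and so it holds in the limit.
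\end{proof}

We use these counts from now on. The operations that involve no meridian are the same for all framings.

\section{Cutting the handle}\label{sec:cut}

Let $P$ be a curve or $\bb$. The two bigons leaving $\theta_\sigma\in\CF(\mu_1,\mu_0)$ have weights $1$ and $vt^{-1}$. Those leaving $\theta_\tau$ have weights $1$ and $ut$. Thus $\theta_\rho$ becomes a cycle on applying $\rho$. Define
\[
\cut P=\big(\CF(\mu_0,P),\ \CF(\mu_1,P),\ m_2^\sigma(\theta_\sigma,\cdot),\ m_2^\tau(\theta_\tau,\cdot)\big).
\]
Recall the following part of the proof of invariance~\cite{OS}.
\begin{itemize}
\item[(T)] If two sets of attaching circles are related by isotopies and handleslides missing the basepoints, the triangle map given by their top generator is a homotopy equivalence.
\end{itemize}
After applying $\sigma$ the weights are $U^{n_w}$ times a power of $t$, and $\theta_\sigma$ is the top generator for the basepoint $w$. The same holds for $\tau$ and $z$. So $\cut P$ is a flip complex. For a curve one filters by its lines, and for the counts of Lemma~\ref{lem:counts} one checks the equivalences modulo $U$.

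With actual holomorphic counts, $\cut\bb$ is Zemke's module for the core of $M(\mu)$ with framing $\lambda$. This is what we denote by $\CFK(M,\mu,\lambda)$. We need two of his results, which hold for all $M$ and all framings.
\begin{itemize}
\item[(Z1)] The homotopy type of $\CFK(M,\mu,\lambda)$ depends only on $(M,\mu,\lambda)$~\cite[Theorem~1.3]{Z2}.
\item[(Z2)] There is an equivalence $\Gamma_1\big(\CFK(M,\mu,\lambda)\big)\simeq\CF^-(M(\lambda))$ over $S$~\cite[Theorem~1.1 and Section~1.2]{Z2}.
\end{itemize}
The $U$-adic completion is permitted there~\cite[Section~1.7]{Z2}. Zemke puts the meridians among the $\beta$-circles. Putting them among the $\alpha$-circles changes the arc system, which does not affect the module of a knot~\cite[Section~1.7]{Z1}.

For a curve $X$ with no line in common with $P$, define
\[
\cut_1\colon\CF(X,P)\to\Mor(\cut X,\cut P),\qquad
\xi\mapsto\big(m_2(\cdot,\xi),\ m_2(\cdot,\xi),\ m_3^\rho(\theta_\rho,\cdot,\xi)\big).
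\]
By the $A_\infty$ relations, $\cut_1$ is a chain map and takes $m_2$ to composition up to homotopy. For a cycle $\xi$ between curves, the definitions give $\cut\Cone(\xi)=\Cone(\cut_1\xi)$.

\begin{proposition}\label{prop:key}
The map $\cut_1\colon\CF(X,P)\to\Mor(\cut X,\cut P)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Filtering by lines, we may assume that $X$ is a line $L$ and that $P$ is a line or $\bb$. By (A3) we may work modulo $U$, and we do so throughout. All holonomies are then trivial. A line $P$ is a genus one diagram of a solid torus, so (T) and (Z2) apply to $P$ in both cases. Write $\cut P=E=(C_0,C_1,f_\sigma,f_\tau)$.

\smallskip
\emph{Step 1: $L$ is horizontal.} This step is modelled on the exact triangle of~\cite{Z2}. Choose a horizontal line $L'$ distinct from $L$ and $P$. Let
\[
p_i\in\CF(\mu_i,L),\qquad q_i\in\CF(L',\mu_i)\qquad(i=0,1)
\]
be the unique intersection points. Let $e\in\CF(L',L)$ be the top generator. It is the point where $L$ crosses $L'$ upwards as $x$ increases. We claim that
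\begin{equation}\label{eq:model}
m_2^\rho(\theta_\rho,p_0)=p_1,\qquad
m_2^\rho(q_1,\theta_\rho)=q_0,\qquad
\sum_\rho m_3^\rho(q_1,\theta_\rho,p_0)=e.
\end{equation}

Lift one of the polygons in question to the plane. Its sides on $\mu_0$ and $\mu_1$ are graphs over $y$ starting at $\theta_\rho$. Its multiplicity would change sign at any further crossing of these sides. So for $\rho=\sigma$ it is the region $g(y)\le x\le\frac12$ from $\theta_\sigma$ up to height about $\frac12$. For $\rho=\tau$ it is the region $-\frac12\le x\le g(y)$ from $\theta_\tau$ down to height about $-\frac12$. These regions miss $y=0$ and have weight $1$, which gives the first two identities. In a rectangle, convexity forces the corner on $L\cap L'$ to be $e$. It also forces this corner to lie over $0<x<\frac12$ for $\sigma$, and over $-\frac12<x<0$ for $\tau$. Exactly one of these alternatives holds. This proves~\eqref{eq:model}.

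In particular $\cut L=\cO(1)$. Under~\eqref{eq:Gamma}, $\cut_1$ becomes
\[
\Phi\colon\CF(L,P)\to\Gamma_1(E),\qquad
\Phi(\xi)=\Big(m_2(p_0,\xi),\ \sum_\rho m_3^\rho(\theta_\rho,p_0,\xi)\Big).
\]
Let $\Res\colon B\to S$ take the coefficient of $t^0$. It satisfies $\Res\circ\,\sigma=\Res\circ\,\tau$. Define
\[
\Xi\colon\Gamma_1(E)\to\CF(L',P),\qquad
\Xi(c_0,c_1)=\Res\Big(m_2(q_1,c_1)+\sum_\rho m_3^\rho(q_1,\theta_\rho,c_0)\Big).
\]
The $A_\infty$ relations for $(q_1,\theta_\rho,c_0)$ give
\[
(d\Xi+\Xi d)(c_0,c_1)=\Res\,(\sigma+\tau)\,m_2(q_0,c_0)=0.
\]
Now let $\xi$ be a cycle. Add the $A_\infty$ relations for $(q_1,\theta_\rho,p_0,\xi)$ over both $\rho$ and apply $\Res$. By~\eqref{eq:model}, modulo boundaries,
\[
\Xi\Phi(\xi)=m_2(e,\xi)+2\Res m_3(q_1,p_1,\xi)+\Res\,(\sigma+\tau)\,m_3(q_0,p_0,\xi)=m_2(e,\xi).
\]
By (T), $\Phi$ is injective on homology. By (Z2) the two homologies have the same finite dimension, so $\Phi$ is a quasi-isomorphism.

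\smallskip
\emph{Step 2: $L$ is vertical.} The complex $\CF(\mu_0,L)$ is the sum of the cones of $1+u$ and of $1+v$. So $(1+u)(1+v)$ is null-homotopic on $W=\Hom_A(\CF(\mu_0,L),C_0)$. Consider the projection
\[
\Mor(\cut L,E)\to\Hom_B(\CF(\mu_1,L),C_1).
\]
Since the $f_\rho$ are equivalences, its kernel is equivalent to the cone of $W\to\sigma^*W\oplus\tau^*W$. Modulo $U$ the map $(\sigma,\tau)\colon A\to B\oplus B$ is injective, and $u,v$ act locally nilpotently on its cokernel $Q$. The kernel is thus quasi-isomorphic to $W\otimes_AQ$. On this complex $(1+u)(1+v)$ is both invertible and null-homotopic. Hence the projection is a quasi-isomorphism.

The complex $\CF(\mu_1,L)$ is the cone of $1+t^{\pm1}$; let $\theta$ be its top generator. Evaluating at $\theta$ and setting $t=1$ is a quasi-isomorphism from $\Hom_B(\CF(\mu_1,L),C_1)$ to $C_1|_{t=1}$. The composite of $\cut_1$ with these two maps is $m_2(\theta,\cdot)|_{t=1}$, which is an equivalence by (T).

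\smallskip
\emph{Step 3: $L$ is arbitrary.} Let $L'\ne P$ be a small perturbation of $L$, with top generator $e\in\CF(L',L)$. Modulo $U$, our polygon counts compute products in the exact Fukaya category of the punctured torus~\cite[Section~13]{Sei}. By the exact triangle for Dehn twists, every exact essential simple closed curve is isomorphic there to a twisted complex of copies of $\mu$ and $\lambda$~\cite[Corollary~3]{LP1}. So $L'$ is isomorphic to a twisted complex $Z$ of horizontal and vertical lines. We may take these distinct from each other and from $L$, $L'$ and $P$. The class of $e$ then factors through $Z$, and we get a commutative diagram
\[
\begin{array}{ccccc}
\HF(L,P)&\to&\HF(Z,P)&\to&\HF(L',P)\\
\downarrow&&\downarrow&&\downarrow\\
H_*\Mor(\cut L,E)&\to&H_*\Mor(\cut Z,E)&\to&H_*\Mor(\cut L',E).
\end{array}
\]
The composite along each row is an isomorphism by (T). The middle vertical map is an isomorphism by Steps~1 and~2. So the left one is injective and the right one is surjective. Exchanging $L$ and $L'$ shows that the left one is also surjective.
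\end{proof}

\begin{lemma}\label{lem:lines}
Every $\cO(ct^d)$ is homotopy equivalent to $\cut L$ for some line $L$, which may be chosen outside any finite subset of $\cL$.
\end{lemma}

\begin{proof}
For each $n\in\Z$ choose $L_n\in\cL$ of class $\lambda+n\mu$ outside the finite set, with trivial holonomy. It is isotopic, away from $w$ and $z$, to a circle meeting $\mu_0$ once. By Proposition~\ref{prop:gen}, $\cut L_n\simeq\cO(c_nt^{d_n})$ for some $c_n$ and $d_n$. For $m\neq n$ the homology of $\CF(L_m,L_n)/U$ has dimension $|m-n|$. Proposition~\ref{prop:key} and~\eqref{eq:dim} give $|d_{n+1}-d_n|=1$ and $|d_{n+3}-d_n|=3$ for all $n$. Hence $n\mapsto d_n$ is a bijection of $\Z$.

Now give $L_n$ holonomy $c$. Its preimage in the cylinder $\R\times\R/\Z$ is connected. Number consecutively the segments into which the lifts of the marker divide it. Lift the generators of $\CF(\mu_0,L_n)$ to $\{x=g(y)\}$ and those of $\CF(\mu_1,L_n)$ to $\{x=\frac12\}$. Rescale each generator by $c$ raised to the number of its segment. This removes $c$ from the differentials and from $f_\sigma$. The triangles defining $f_\tau$ end on $\{x=-\frac12\}$ instead, so $f_\tau$ is multiplied by $c^{\pm1}$. As $c$ varies we obtain every unit of $S$.
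\end{proof}

\section{The proofs of Theorems~\ref{thm:class} and~\ref{thm:main}}\label{sec:proof}

Let $P$ be a curve or $\bb$. Call a cycle $\xi\in\CF(X,P)$ an \emph{equivalence} if
\[
m_2(\cdot,\xi)\colon\CF(L,X)\to\CF(L,P)
\]
is a quasi-isomorphism for every line $L$ distinct from those of $X$ and $P$. Two curves are \emph{equivalent} if a third curve admits equivalences to both. These definitions make no reference to a framing. The next lemma shows that any one framing detects them.

\begin{lemma}\label{lem:detect}
For each framing, a cycle $\xi\in\CF(X,P)$ is an equivalence if and only if $\cut_1\xi$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let $G=\Cone(\cut_1\xi)$. Proposition~\ref{prop:key} identifies $m_2(\cdot,\xi)$, on homology, with composition with $\cut_1\xi$. So $\xi$ is an equivalence exactly when $\Mor(\cut L,G)$ is acyclic for all the allowed $L$. This holds if $G$ is contractible. Conversely, if it holds, then $\Mor(\cO(ct^d),G)$ is acyclic for all $c$ and $d$, by Lemma~\ref{lem:lines}. By Proposition~\ref{prop:gen}, $\Mor(G,G)$ is acyclic, so $G$ is contractible.
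\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The statement about morphisms is Proposition~\ref{prop:key}. We show that every flip complex is homotopy equivalent to $\cut X$, with $X$ avoiding any given finite subset of $\cL$. This holds for $\cO(ct^d)$ by Lemma~\ref{lem:lines}. Suppose it holds for $E$ and $E'$, and represent them by curves $X$ and $X'$ without common lines. A closed morphism $E\to E'$ is homotopic to $\cut_1\xi$ for a cycle $\xi\in\CF(X,X')$, so its cone is represented by $\Cone(\xi)$. Proposition~\ref{prop:gen} completes the induction.

Equivalent curves have homotopy equivalent cuts, by Lemma~\ref{lem:detect}. Conversely, suppose $\cut X\simeq\cut X'$. Represent this flip complex by a curve $X''$ sharing no line with $X$ or $X'$. By Proposition~\ref{prop:key}, the two homotopy equivalences come from cycles in $\CF(X'',X)$ and $\CF(X'',X')$. These cycles are equivalences by Lemma~\ref{lem:detect}.
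\end{proof}

In particular $\HF(X,X')$, computed from representatives without common lines, depends only on equivalence classes. Before proving the main theorem we check that the limit in Lemma~\ref{lem:counts} does no harm.

\begin{lemma}\label{lem:limit}
With the counts of Lemma~\ref{lem:counts}, $\cut_{\mu,\lambda}\bb\simeq\CFK(M,\mu,\lambda)$ for every framing.
\end{lemma}

\begin{proof}
Let $W$ be the morphism complex between these two flip complexes. By Theorem~\ref{thm:class} it is quasi-isomorphic to a finitely generated free complex over $S$. Such a complex is a sum of copies of $S$ and of cones of maps $U^k\colon S\to S$. If $N$ exceeds all the exponents $k$, then $H_*(W/U^N)$ and $H_*(W)$ have the same image in $H_*(W/U)$.

Modulo $U^N$, only finitely many domains contribute to $\cut\bb$. By Lemma~\ref{lem:counts}(2) and (Z1), the two flip complexes are homotopy equivalent modulo $U^N$. So some cycle of $W$ is a homotopy equivalence modulo $U$. By (A3) it is a homotopy equivalence.
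\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix one framing $(\mu,\lambda)$ and let $X=\handle_{\mu,\lambda}\CFK(M,\mu,\lambda)$. By Lemma~\ref{lem:limit} there is a homotopy equivalence $\cut_{\mu,\lambda}X\to\cut_{\mu,\lambda}\bb$. By Proposition~\ref{prop:key} it is homotopic to $\cut_1\xi$ for a cycle $\xi\in\CF(X,\bb)$. By Lemma~\ref{lem:detect}, $\xi$ is an equivalence.

Let $(\mu',\lambda')$ be any other framing. Applying Lemmas~\ref{lem:detect} and~\ref{lem:limit} in that framing to the same $\xi$ gives
\[
\cut_{\mu',\lambda'}X\simeq\cut_{\mu',\lambda'}\bb\simeq\CFK(M,\mu',\lambda').
\]
So $\bg(M)=X$ has the required property. It is unique by Theorem~\ref{thm:class}.
\end{proof}

\section{Comments on related work and remaining questions}\label{sec:comments}

Lekili and Perutz~\cite{LP1} proposed to regard a manifold with torus boundary as a module over the Fukaya category of the marked torus. Auroux~\cite{Aur} describes the hat bordered invariants in the same spirit. The equivalence $\xi$ above says that $\bg(M)$ represents this module. Flip complexes are ungraded perfect complexes on the formal Tate curve, written in a chart around the node, and $\cut$ is a family Floer functor in the sense of~\cite{Abo}. This is the link between Theorem~\ref{thm:class} and~\cite{LP2}. In these terms, Theorem~\ref{thm:main} says that changing the meridian acts on knot Floer data by the mirror of the corresponding mapping class.

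There are earlier algebraic formulas for a change of meridian. Hedden and Levine compute the complex of a dual knot~\cite{HL}, and Zemke computes its flip complex by tensoring with Hopf link bimodules~\cite{Z1}. What Theorem~\ref{thm:main} adds is that all of these complexes are cuts of a single curve. It also addresses the question in~\cite[Section~1.7]{Z2} of how his modules relate to the curves of~\cite{KWZ,Han}. In another direction, Guth and Kang extend the correspondence modulo $uv$ to certain endomorphisms~\cite{GK}.

For a knot in $S^3$, cutting $\bg(M)$ and setting $U=0$ gives the type~D structure over $\F[u,v]/(uv)$ used in~\cite{KWZ}. So $\bg(M)$ determines $\widehat{\HF}(M)$.

Three things are not proved here. First, we do not track gradings, and we work only over the two-element field. Second, our curves are not in the normal form of~\cite{Han}, and we have not identified his model of the Fukaya category with ours. The proof of Theorem~\ref{thm:main} uses only the $A_\infty$ relations, (T), and the equality of dimensions from (Z2) to compare the cuts of $\bb$ in different framings, so it applies to any other model of a decorated curve for which these are verified. Third, Lipshitz, Ozsv\'ath and Thurston define a minus bordered invariant as a module over a weighted $A_\infty$ algebra~\cite{LOT2}. One expects it to be equivalent to $\bg(M)$, but we make no claim about this.

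\section{The proofs of Theorem~\ref{thm:pair} and Corollary~\ref{cor:unknot}}\label{sec:pair}

Flip complexes have a tensor product
\[
E\otimes E'=(C_0\otimes_AC_0',\ C_1\otimes_BC_1',\ f_\sigma\otimes f_\sigma',\ f_\tau\otimes f_\tau').
\]
We use the following case of Zemke's connected sum and gluing formula~\cite[Section~1.3]{Z1}, \cite[Theorem~1.6]{Z2}.
\begin{itemize}
\item[(Z3)] Let $E$ and $E'$ be the flip complexes of two framed, rationally null-homologous knots. Then $\Gamma_1(E\otimes E')$ computes, as an $S$-module, $\HF^-$ of the union of their exteriors along $\mu\mapsto\mu'$, $\lambda\mapsto-\lambda'$.
\end{itemize}
The larger completion used in~\cite{Z1} gives the same homology as ours. Modulo $U$, the quotient of the two cones is the cone of $f_\sigma$ on power series tails in $v$, plus the cone of $f_\tau$ on tails in $u$, and both are acyclic.

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
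By Theorem~\ref{thm:main} we may compute in any framing. Choose $\mu$ different from the rational longitudes of $M_1$ and $M_2$, so that both cores are rationally null-homologous. Put $E=\CFK(M_1,\mu,\lambda)$ and $E'=\CFK(M_2,\mu,\lambda)$. By Theorem~\ref{thm:class},
\[
\HF\big(\bg(M_1),\bg(M_2)\big)\cong H_*\Mor(E,E').
\]

Let $\bar f_\rho$ be a homotopy inverse of $f_\rho$, and let $E^\vee=(C_0^*,C_1^*,\bar f_\sigma^{\,*},\bar f_\tau^{\,*})$. Precomposition with $\bar f_\rho$ identifies each of the last two summands of $\Mor(E,E')$ with $\Hom_B(C_1,C_1')$. The map to them from the second summand becomes homotopic to the diagonal. Cancelling it leaves
\[
\Mor(E,E')\simeq\Cone\Big(\Hom_A(C_0,C_0')\to\Hom_B(C_1,C_1'),\ \ g_0\mapsto\sum_\rho f'_\rho\,g_0\,\bar f_\rho\Big)=\Gamma_1(E^\vee\otimes E').
\]

It remains to identify $E^\vee$. Exchange the two sets of attaching circles in the diagram for $M_1$. This reverses the orientations of both the manifold and the knot, so it gives a diagram for $(-M_1,\mu,-\lambda)$. Its complexes $\CF(\bb,\mu_i)$ are dual to $C_i$. Its structure maps are the triangle maps for the top generators of $\rho^*\CF(\mu_0,\mu_1)$. These are homotopy inverse to the maps $m_2^\rho(\cdot,\theta_\rho)$, which are the transposes of the $f_\rho$ by cyclic symmetry of triangles. Hence $E^\vee\simeq\CFK(-M_1,\mu,-\lambda)$. The gluing in (Z3) is then the identity of $T$, and the theorem follows.
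\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unknot}]
Let $K\subset S^3$ have unknotting number $n$, and let $E$ be its flip complex in the Seifert framing. We first show that $U^n\cdot\mathrm{id}_E$ factors through $\cO(1)$ up to homotopy.

In this case we may take $C_0$ to be the completion of the bigraded complex, $C_1=B$, and $f_\sigma,f_\tau$ the homogeneous maps of the mapping cone formula~\cite{OS-surgery}. Alishahi and Eftekhary~\cite[Section~2]{AE} construct chain maps $a_0\colon A\to C_0$ and $b_0\colon C_0\to A$ whose composites are both homotopic to $v^n$. They preserve the Maslov grading and raise the Alexander grading by $i\ge0$ and $j\ge0$ respectively, where $i+j=n$.

The maps $a=u^ia_0$ and $b=u^jb_0$ preserve the Alexander grading, and $ab\simeq U^n$. Their degrees force $f_\rho a=U^i$ and $\rho^*b\simeq U^jf_\rho$. We obtain closed morphisms
\[
(a,U^i,0)\colon\cO(1)\to E,\qquad(b,U^j,h_\rho)\colon E\to\cO(1),
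\]
with each $h_\rho$ of odd Maslov degree. Their composite differs from $U^n\cdot\mathrm{id}_E$, up to homotopy, by a morphism $(0,0,h'_\rho)$. Each $h'_\rho$ is an odd cycle in $\Hom_B(\rho^*C_0,B)$. The homology of that complex is even, so the difference is null-homotopic.

Write $Y=-M_1\cup_TM_2$, noting that mirroring preserves the unknotting number. Let $L_1$ and $L_2$ be horizontal lines with trivial holonomy for the two Seifert framings, so that each cuts to $\cO(1)$ in its own framing. Apply Theorems~\ref{thm:class} and~\ref{thm:main} in the first framing. Then $U^{n_1}$, acting on $\HF(\bg(M_1),\bg(M_2))$, factors through $\HF(L_1,\bg(M_2))$. In the second framing, $U^{n_2}$ acting on this last module factors through $\HF(L_1,L_2)$. That module is $\HF^-$ of $S^3$, a lens space or $S^1\times S^2$, so it is torsion-free. Hence $U^{n_2}$ kills the torsion of $\HF(L_1,\bg(M_2))$, and $U^{n_1+n_2}$ kills that of $\HF(\bg(M_1),\bg(M_2))$. By Theorem~\ref{thm:pair} the latter module is $\HF^-(Y)$.
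\end{proof}

\begin{thebibliography}{99}

\bibitem{Abo} M. Abouzaid, \emph{The family Floer functor is faithful}, J. Eur. Math. Soc. 19 (2017).

\bibitem{AE} A. Alishahi and E. Eftekhary, \emph{Knot Floer homology and the unknotting number}, Geom. Topol. 24 (2020); arXiv:1810.05125.

\bibitem{Aur} D. Auroux, \emph{Fukaya categories of symmetric products and bordered Heegaard-Floer homology}, J. G\"okova Geom. Topol. 4 (2010).

\bibitem{GK} G. Guth and S. Kang, \emph{Satellites and telescopes: a concordance formula for bordered Floer homology}, arXiv:2606.16120.

\bibitem{Han} J. Hanselman, \emph{Knot Floer homology as immersed curves}, arXiv:2305.16271.

\bibitem{HRW} J. Hanselman, J. Rasmussen and L. Watson, \emph{Bordered Floer homology for manifolds with torus boundary via immersed curves}, J. Amer. Math. Soc. 37 (2024); arXiv:1604.03466.

\bibitem{HL} M. Hedden and A. S. Levine, \emph{A surgery formula for knot Floer homology}, Quantum Topol. 15 (2024).

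\bibitem{HHSZ} K. Hendricks, J. Hom, M. Stoffregen and I. Zemke, \emph{Naturality and functoriality in involutive Heegaard Floer homology}, arXiv:2201.12906.

\bibitem{KWZ} A. Kotelskiy, L. Watson and C. Zibrowius, \emph{A mnemonic for the Lipshitz--Ozsv\'ath--Thurston correspondence}, arXiv:2005.02792.

\bibitem{LP1} Y. Lekili and T. Perutz, \emph{Fukaya categories of the torus and Dehn surgery}, Proc. Natl. Acad. Sci. USA 108 (2011); arXiv:1102.3160.

\bibitem{LP2} Y. Lekili and T. Perutz, \emph{Arithmetic mirror symmetry for the 2-torus}, arXiv:1211.4632.

\bibitem{LOT} R. Lipshitz, P. Ozsv\'ath and D. Thurston, \emph{Bordered Heegaard Floer homology}, Mem. Amer. Math. Soc. 254 (2018).

\bibitem{LOT2} R. Lipshitz, P. Ozsv\'ath and D. Thurston, \emph{Bordered $\HF^-$ for three-manifolds with torus boundary}, arXiv:2305.07754.

\bibitem{MO} C. Manolescu and P. Ozsv\'ath, \emph{Heegaard Floer homology and integer surgeries on links}, arXiv:1011.1317.

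\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. 159 (2004).

\bibitem{OS-surgery} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and integer surgeries}, Algebr. Geom. Topol. 8 (2008).

\bibitem{Sei} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{Z1} I. Zemke, \emph{Bordered manifolds with torus boundary and the link surgery formula}, arXiv:2109.11520.

\bibitem{Z2} I. Zemke, \emph{A general Heegaard Floer surgery formula}, arXiv:2308.15658.

\end{thebibliography}

\end{document}
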